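\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathfrak F}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Sharp $L^q$ estimates at generic caustics\\ and regularity of Fourier integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the $L^q$ norms of oscillatory functions $u_\lambda$ at generic caustics, in every dimension $d$ and without restriction on the corank. For an open dense set of phases, which contains the stable ones, $u_\lambda$ is bounded in $L^q$ for $2\le q<4$, and
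\[
\|u_\lambda\|_{L^q}^q=O(\lambda^{k(q-k-3)/6+\eps}),\qquad 2k+2\le q\le 2k+4,\quad 1\le k\le d.
\]
For a generic phase the exponent is sharp whenever points of corank $k$ are present. No classification of singularities is used. The main step is a mean value theorem for cubic phases, which shows that Berry's twinkling exponents equal $(\ell-1)(\ell-2)/6$ for $\ell\le d+2$. We deduce $L^p\to L^q$ estimates for Fourier integral operators, in particular for half-wave operators with generic symbols.
\end{abstract}

\begin{flushright}
\small Twinkle, twinkle, little star,\\
How I wonder what you are!\\[2pt]
Jane Taylor, \emph{The Star}, 1806.
\end{flushright}

\section{Introduction}

Light that has crossed an irregular medium gathers on caustics. The more degenerate a caustic is, the brighter it is, and the smaller is the region that it illuminates. An $L^q$ norm weighs these two effects against each other. The same balance governs the $L^p\to L^q$ regularity of Fourier integral operators. We ask which singularity wins when the wave is in general position. In high dimensions generic caustics have moduli and no classification is available. Nevertheless the answer is simple: if points of corank $k$ are present, they dominate for $2k+2\le q\le 2k+4$.

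The basic object is the oscillatory function
\begin{equation}\label{u}
u_\lambda(x)=\lambda^{d/2}\int_{\R^d}e^{i\lambda(x\cdot\alpha-S(\alpha))}a(\alpha)\,d\alpha,
\qquad x\in\R^d,\quad\lambda\ge2,
\end{equation}
where $S$ is smooth and real and $a\in C_0^\infty$. Its $L^2$ norm does not depend on $\lambda$. The caustic is the image under $\nabla S$ of the zero set of $\D=\det S''$.

We recall what is known. Duistermaat \cite{Du} found the growth of $\|u_\lambda\|_{L^\infty}$ at simple caustics; see \cite{AGV} for later work and \cite{GW} for rougher amplitudes. Colin de Verdi\`ere \cite{CdV} proved pointwise bounds at simple and parabolic singularities. These arguments use normal forms, and generic caustics are simple only for $d\le5$. Joly, M\'etivier and Rauch \cite{JMR}, motivated by the absorption of nonlinear waves, studied the critical exponent below which $u_\lambda$ stays bounded in $L^q$. For a fold it equals $4$. Comech \cite{Co} took up this question for Fourier integral operators. He treated caustics of corank one and index $m$, and showed that they do not affect the $L^1\to L^q$ estimates for $q<2+2/m$. The estimates for $p\le q\le2$, which hold whatever the caustics are, go back to Seeger, Sogge and Stein \cite{SSS}.

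For random phases, Berry \cite{Be} predicted that the mean of $|u_\lambda|^{2\ell}$ grows like a universal power $\lambda^{\nu_\ell}$. He computed these \emph{twinkling exponents} for $d=1,2$ by comparing the scaling laws of the singularities in Arnold's lists. For $d=2$ the first values are $\nu_2=0$, $\nu_3=1/3$, $\nu_4=1$.

We prove that $\nu_\ell=(\ell-1)(\ell-2)/6$ whenever $\ell\le d+2$, and that the same upper bound holds, without averaging, for each phase in an open dense set. In particular, the critical exponent of a generic caustic is $4$ in every dimension. For Fourier integral operators with such caustics we obtain the caustic-insensitive region that \cite{Co} gives for folds. It is followed by a fan of sectors in the $(1/p,1/q)$-plane, one for each corank.

\bigskip

The proof has two parts. First we add a random cubic polynomial to the phase. The mean of $|u_\lambda|^{2\ell}$ is then controlled by the measure of the set of pairs of $\ell$-point configurations whose moments of orders $1$, $2$, $3$ agree up to $1/\lambda$. The first two moments determine a configuration up to the action of $O(\ell-1)$, a symmetry familiar from sharp Strichartz inequalities \cite{HZ}. Note that $\nu_\ell=\frac13\dim O(\ell-1)$. We estimate the probability that two random rotations produce the same third moment by an induction based on the identity
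\begin{equation}\label{recursion}
\nu_\ell=\nu_{\ell-3}+\ell-3.
\end{equation}
Related mean values occur in Tarry's problem \cite{ACK,BGZZ}, which asks for which $q$ the integral over all coefficients converges. Here we need the rate of divergence for smaller $q$.

In the second part we remove the average. For a stable caustic this is natural, since all nearby caustics are equivalent to it. Stability is not generic, but it implies an inequality that is generic. We show that this inequality makes $\|u_\lambda\|_{L^{2\ell}}^{2\ell}$ a slowly varying function of the phase.

Section \ref{s-caustics} introduces the inequality, and Section \ref{s-main} states the results. The mean value theorem is proved in Section \ref{s-mean}, and the estimates for individual caustics in Section \ref{s-micro}. Section \ref{s-wave} treats half-wave operators. The appendices contain the proof of genericity and a lemma on non-stationary phase.

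\section{Weakly stable caustics}\label{s-caustics}

\subsection{Oscillatory functions}

For $z=(z_1,\dots,z_{2\ell})\in(\C^d)^{2\ell}$, set $\varsigma_j=1$ for $j\le\ell$ and $\varsigma_j=-1$ for $j>\ell$, and define
\[
M_i(z)=\sum_{j=1}^{2\ell}\varsigma_j\,z_j^{\otimes i},\qquad i=1,2,3.
\]
Let $\mathcal P_D$ be the space of complex polynomials of degree at most $D$ on $\C^d$. Put $D_0=4d+7$.

Recall that $S$ is (infinitesimally) \emph{stable} at $\alpha^0$ if $1,\alpha_1,\dots,\alpha_d$ span the quotient of the ring of germs at $\alpha^0$ by the ideal generated by the components of $\nabla S-\nabla S(\alpha^0)$; see \cite{AGV}. The standard caustics $A_m$, $D_m$, $E_6$, $E_7$, $E_8$ are stable.

\begin{definition}\label{def-ws}
$S$ is \emph{weakly stable} at $\alpha^0$ if there are $C,r>0$ such that, with $\ell=d+2$,
\begin{equation}\label{ws}
|M_2(z)|+|M_3(z)|\le C\Big(|M_1(z)|+\sum_{j}|\nabla P(z_j)-\nabla P(z_1)|\Big)
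\end{equation}
for all $z_j\in\C^d$ within distance $r$ of $\alpha^0$, and all $P\in\mathcal P_{D_0}$ within distance $r$ of the Taylor polynomial of $S$ of degree $D_0$ at $\alpha^0$.
\end{definition}

Placing pairs of points with opposite signs at $z_1$, we see that \eqref{ws} then holds for all $\ell\le d+2$.

\begin{lemma}\label{l-generic}
\begin{enumerate}
\item[(i)] Replacing $D_0$ by any $D\ge D_0$ gives an equivalent definition.
\item[(ii)] A stable germ is weakly stable.
\item[(iii)] Let $U\subset\R^d$ be open and $K\subset U$ compact. The real functions that are weakly stable at every point of $K$ form an open dense subset of $C^\infty(U,\R)$. For each $D$, the constants $C,r$ are locally uniform in $(S,\alpha^0)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{a-generic}.

\begin{example}\label{ex}
By Thom's transversality theorem, for generic $S$ the set where $S''$ has corank $k$ is empty or is a submanifold of codimension $k(k+1)/2$. If $d=k(k+1)/2$, this set is nonempty for all $S$ near
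\[
\sum_{i\le k}\alpha_i^3+\sum_{i<j\le k}(\alpha_{ij}^2+\alpha_{ij}\alpha_i\alpha_j).
\]
For larger $d$, add squares of further variables.
\end{example}

\subsection{Canonical relations}

Let $\dim X=\dim Y=n=d+1$, and let $\mathbf C\subset T^*X\setminus0\times T^*Y\setminus0$ be a homogeneous canonical relation that is a local graph. In suitable coordinates, $\mathbf C$ is locally parametrized by a phase $x\cdot\theta-S(y,\theta)$ with $\theta_n>0$ \cite[\S25.3]{Ho}.

\begin{definition}
$\mathbf C$ has \emph{weakly stable fronts} if near each of its points it has such a parametrization for which the functions $\alpha\mapsto S(y,\alpha,1)$ are weakly stable.
\end{definition}

\section{Main results}\label{s-main}

For $q\ge2$ define
\begin{equation}\label{nu}
\nu(q)=\max_{k=0,1,2,\dots}\frac{k(q-k-3)}6 .
\end{equation}
The term with index $k$ is the largest for $2k+2\le q\le2k+4$. Thus $\nu$ is linear between consecutive even integers, and $\nu(2\ell)=\nu_\ell:=(\ell-1)(\ell-2)/6$.

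\begin{theorem}\label{t-main}
Let $S$ be weakly stable at every point of $\operatorname{supp}a$. Then, for every $\eps>0$,
\begin{align}
\|u_\lambda\|_{L^q}&\le C_q, && 2\le q<4,\label{main1}\\
\|u_\lambda\|^q_{L^q}&\le C_\eps\lambda^{\nu(q)+\eps}, && 4\le q\le 2d+4.\label{main2}
\end{align}
The constants are uniform for amplitudes in a bounded subset of $C^\infty_0(K)$, $K$ compact, and for phases in a compact family of functions weakly stable on $K$.

If the set $\{a\ne0\}$ contains a nonempty submanifold of codimension $k(k+1)/2$ on which $S''$ has corank $k$, then
\begin{equation}\label{main3}
\|u_\lambda\|^q_{L^q}\ge c\lambda^{\nu(q)},\qquad 2k+2\le q\le 2k+4.
\end{equation}
\end{theorem}

The upper bounds rest on a mean value theorem that requires no regularity at all.

\begin{theorem}\label{t-mean}
Let $B\subset\R^d$ be a ball, and let $\mathcal G$ be a ball centered at $0$ in the space of real polynomials of degree at most $3$ without constant term. For all measurable $f$ with $|f|\le1$,
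\begin{equation}\label{mean}
\int_{\mathcal G}\Big|\lambda^{d/2}\int_Be^{i\lambda g(\alpha)}f(\alpha)\,d\alpha\Big|^q dg
\le C\lambda^{\nu(q)}(\log\lambda)^C,\qquad 2\le q\le2d+4.
\end{equation}
If $f=ae^{-i\lambda S}$ with $S$ smooth and $0\not\equiv a\in C_0^\infty(B)$, and $\mathcal G$ is large enough, then the left side is at least $c\lambda^{\nu(q)}$.
\end{theorem}

As in \cite{Co}, we write $\delta_p=\frac1p-\frac12$ and $\delta_q=\frac12-\frac1q$. Set
\begin{equation}\label{kappa}
\kappa(p,q)=\max_{0\le k\le n-1}\frac k6\big((k+3)\delta_q-(k+1)\delta_p\big).
\end{equation}
The term with index $k$ is the largest in the sector
\begin{equation}\label{sector}
\tfrac{k}{k+1}\,\delta_p\le\delta_q\le\tfrac{k+1}{k+2}\,\delta_p .
\end{equation}

\begin{theorem}\label{t-fio}
Let $\mathbf C$ be a local graph with weakly stable fronts, and let $\F\in I^\mu(X,Y,\mathbf C)$ have a compactly supported kernel. Let $1<p<2\le q$ and $\delta_q\le\frac n{n+1}\delta_p$. Then for every $\eps>0$
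\begin{equation}\label{fio}
\F:\ L^p_{\mu+n\delta_p+\delta_q+\kappa(p,q)+\eps}(Y)\to L^q(X).
\end{equation}
If $\delta_q<\delta_p/2$, the estimate is caustic-insensitive: $\kappa(p,q)=0$, and one may take $\eps=0$.
\end{theorem}

\begin{remark}
For caustics of type $A_{m+1}$, the insensitive range in \cite{Co} is $\delta_q<\delta_p/(m+1)$. Theorem \ref{t-fio} gives $\delta_q<\delta_p/2$ for all $m$ and all coranks. Its hypothesis, however, concerns each source point $y$ separately, whereas in \cite{Co} the singularity is unfolded by $x$ and $y$ together. The hypothesis is generic for translation invariant operators (Section \ref{s-wave}). We do not claim that it is generic among all canonical relations.
\end{remark}

\begin{remark}
We do not remove the $\eps$ in \eqref{main2}. Also, if the largest corank of a given phase is $k_0$, we determine its exponent only for $q\le2k_0+4$. For large $q$ the exponent depends on more than the corank, as the fold and the cusp already show.
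\end{remark}

\section{The mean value theorem: rotations and induction}\label{s-mean}

In this section $0<\eps<1/2$ and $m=\ell-1$, so that $\nu_\ell=m(m-1)/6$. We write $A\lessapprox A'$ for $A\le C|\log\eps|^CA'$. Tensors carry the Euclidean norm.

\begin{proposition}\label{p-volume}
If $\ell\le d+2$, then
\[
\big|\{z\in B^{2\ell}:\ |M_1(z)|+|M_2(z)|+|M_3(z)|\le\eps\}\big|\lessapprox\eps^{\ell d-\nu_\ell}.
\]
\end{proposition}

This implies \eqref{mean}. For $q=2\ell$, majorize $1_{\mathcal G}$ by a nonnegative Schwartz function with compactly supported Fourier transform, expand the power, and integrate in $g$ first. The result is at most $C\lambda^{\ell d}$ times the above measure, with $\eps\approx1/\lambda$. The other values of $q$ follow from H\"older's inequality.

\subsection{Reduction to random rotations}

Let $H\subset\R^\ell$ be the hyperplane of vectors with zero sum. We describe $\ell$ points of $\R^N$ by their barycenter and by the matrix $\xi$ whose columns $\xi_j$ are their positions relative to it. The rows of $\xi$ lie in $H$, so we may regard $\xi$ as an $N\times m$ matrix, with singular values $s_1\ge\dots\ge s_m\ge0$. Put
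\[
T(\xi)=\sum_{j=1}^\ell\xi_j^{\otimes3},\qquad \Omega(\xi)=\prod_{i<m}s_i^{-2(m-i)}.
\]
Replacing $\xi$ by $\xi O$, where $O\in O(H)$, preserves the first two moments of the points. It changes the third by $T(\xi O)-T(\xi)$.

We use the classical Jacobians of matrix factorizations \cite{Mu}. For $N\ge m$, the singular values have density $c\prod_{i<j}(s_i^2-s_j^2)\prod s_i^{N-m}$. Hence, for $F\ge0$,
\begin{equation}\label{svd}
\int F(s)\,\Omega(\xi)\,d\xi\lesssim\int F(s)\prod_{i\le m}s_i^{N-m}\,ds .
\end{equation}

\begin{proposition}\label{p-rot}
Let $O,O'$ be independent and uniformly distributed in $O(H)$. For $\xi$ in a bounded set,
\begin{equation}\label{rot}
\PP\big(|T(\xi O)-T(\xi O')|\le\eps\big)\lessapprox\eps^{2\nu_\ell}\,\Omega(\xi).
\end{equation}
\end{proposition}

Partition the space of tensors into cubes of diameter $\eps$ and use $2xy\le x^2+y^2$. Then \eqref{rot} gives, for bounded $\xi,\eta$ and any tensor $t$,
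\begin{equation}\label{rot2}
\PP\big(|T(\xi O)-T(\eta O')-t|\lesssim\eps\big)\lessapprox\eps^{2\nu_\ell}\big(\Omega(\xi)+\Omega(\eta)\big).
\end{equation}

\begin{lemma}\label{l-gram}
For an $N\times m$ matrix $\xi$ with $N\ge m-1$, and $\delta>0$,
\[
\big|\{\eta:\ |\eta\eta^T-\xi\xi^T|\le\delta\}\big|\lesssim\delta^{Nm-m(m-1)/2}\prod_{i\le m}(s_i+\sqrt\delta)^{m-1-N}.
\]
\end{lemma}

\begin{proof}
We may assume that $\xi\xi^T$ is diagonal with decreasing entries. Let $r$ be the number of $s_i$ exceeding a large multiple of $\sqrt\delta$. The first $r$ rows of $\eta$ have lengths comparable to $s_1,\dots,s_r$ and are almost orthogonal. Choose the rows one after another. The projection of row $i$ on the span of the rows $j\le\min(i-1,r)$ has length $O(\sqrt\delta)$ and lies in a set of measure $O(\prod_j\delta/s_j)$. For $i\le r$, the remaining component lies in a spherical shell of measure $O(\delta s_i^{m-i-1})$. For $i>r$ it lies in a ball of radius $O(\sqrt\delta)$. In the product of these bounds, each $s_j$ with $j\le r$ has exponent $(m-j-1)-(N-j)=m-1-N$. The power of $\delta$ is determined by homogeneity.
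\end{proof}

\begin{proof}[Proof of Proposition \ref{p-volume}, given Proposition \ref{p-rot}]
Let $\xi,\eta$ describe the two halves of $z$. The barycenters differ by $O(\eps)$, which gives a factor $\eps^d$. Also $\xi\xi^T-\eta\eta^T$ and $T(\xi)-T(\eta)$ are $O(\eps)$. Average the last condition over rotations by \eqref{rot2}, use the symmetry between $\xi$ and $\eta$, and apply Lemma \ref{l-gram}. The measure is
\[
\lessapprox\eps^{d+2\nu_\ell+dm-3\nu_\ell}\int_{|\xi|\lesssim1}\Omega(\xi)\prod_{i\le m}(s_i+\sqrt\eps)^{m-1-d}\,d\xi .
\]
For $d\ge m$ the integral is $\lessapprox1$ by \eqref{svd}.

For $d=m-1$, apply the density formula to $\xi^T$. It bounds $\Omega\,d\xi$ by $C\prod_{i<m}ds_i/s_i$, which suffices where $s_{m-1}\ge\eps^{m^2}$. The remaining $\xi$ have measure $O(\eps^{m^2})$, and for them we simply ignore the cubic condition.
\end{proof}

\subsection{Three lemmas}

Let $m\ge3$. Let $W$ be the product of two copies of the unit sphere of $H$, with its uniform probability measure. It has dimension $2m-2$. We view $w=(e,e')\in W$ as $2\ell$ points on a line; then $M_1(w)=M_2(w)=0$. Define
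\[
V_{abc}=|(w_a-w_b)(w_a-w_c)(w_b-w_c)|,\qquad
\tau(w)=\min_{|J|=2\ell-5}\ \min_{a\in J}\ \max_{b\in J}\ \max_{c}V_{abc},
\]
where $J\subset\{1,\dots,2\ell\}$ and $1\le c\le2\ell$. The first lemma selects a separated triple, in the spirit of \cite{BG}.

\begin{lemma}\label{l-triple}
For any $F_1,\dots,F_{2\ell}\ge0$ there are $a,b,c$ with $V_{abc}\ge\tau(w)/2\ell$ and
$\prod_jF_j\le F_a^{2\ell-6}F_b^4F_c^2$.
\end{lemma}

\begin{proof}
Let $J$ index the $2\ell-5$ largest numbers, and let $F_a$ be the largest. Choose $b\in J$ with $\max_cV_{abc}\ge\tau(w)$. We have $\sum_c\varsigma_c(w_a-w_c)(w_b-w_c)=0$. So there is a $c$, different from the index of the smallest number, with $V_{abc}\ge\tau(w)/2\ell$. Bound the $2\ell-6$ largest factors by $F_a$, the next four by $F_b$, and the last two by $F_c$.
\end{proof}

\begin{lemma}\label{l-tau}
$\PP\big(|M_3(w)|\le\eps,\ \tau(w)\le t\big)\lesssim\eps\,t^{2m-5}$ for all $t>0$.
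\end{lemma}

\begin{proof}
The critical points of $\sum e_j^3$ on the unit sphere of $H$ are the vectors whose coordinates take just two values. At such a point, the tangent space consists of the vectors $v$ with zero sum on each of the two groups of indices. The Hessian is a nonzero multiple of the difference of the sums $\sum v_j^2$ over the two groups. Thus $M_3$ is a Morse function on $W$. Since $\dim W\ge4$, a ball of radius $O(t)$ whose center is at distance $\rho$ from the critical set meets $\{|M_3|\le\eps\}$ in measure
\begin{equation}\label{ball}
O\big(\eps\,t^{2m-3}/(\rho+t)\big).
\end{equation}
In particular we may assume that $t$ is small.

Suppose that $\tau(w)\le t$. Take $J$ and $a$ realizing the minimum, and take $b\in J$ with $|w_a-w_b|$ maximal. If $|w_a-w_b|$ exceeds a small constant, every $w_c$ is within $O(t)$ of $w_a$ or $w_b$. Then $w$ is within $O(t)$ of a critical point, and \eqref{ball} applies. Otherwise some $w_c$ is at distance $\gtrsim1$ from both $w_a$ and $w_b$, so $|w_a-w_b|\lesssim t$. Then $w$ is within $O(t)$ of the six-dimensional space $\Pi_J\subset\R^{2\ell}$ of vectors that are constant on $J$.

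We claim that $\Pi_J$ is transversal to $W$ in $\R^{2\ell}$. Suppose this fails at $w$. Let $w_j=x$ on $J$, and let $n_\pm$ count the indices in $J$ of each sign. Then there are affine functions $\phi_\pm$ on $\R$, not both zero, such that
\[
\phi_{\varsigma_j}(w_j)=0\quad(j\notin J),\qquad n_+\phi_+(x)+n_-\phi_-(x)=0.
\]
Say $\phi_+\ne0$. Since $e$ is not constant, $n_+\phi_+(x)\ne0$, and therefore $n_-\phi_-(x)\ne0$. Thus $e$ and $e'$ each take two values, and they take the value $x$ exactly $n_+$ and $n_-$ times. As they are unit vectors in $H$, we get $x^2=1/n_+-1/\ell=1/n_--1/\ell$. This is impossible because $|J|$ is odd.

Hence $w$ is within $O(t)$ of the compact surface $\Pi_J\cap W$. Cover this surface by boundedly overlapping balls of radius $t$. For $\rho\ge t$, at most $O(\rho^2/t^2)$ of them lie within distance $\rho$ of the critical set. Summing \eqref{ball} over dyadic $\rho\lesssim1$ gives $O(\eps t^{2m-5})$.
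\end{proof}

\begin{lemma}\label{l-extra}
Let $\xi,\eta$ range over a bounded set of $N\times(N-1)$ matrices, and $g,g'$ over a bounded subset of $\R^N$. Let $\delta\gtrsim\eps$, and let $E$ be the set where
\[
|\xi\xi^T+gg^T-\eta\eta^T-g'g'^T|\lesssim\eps^2,\qquad|gg^T-g'g'^T|\lesssim\delta .
\]
Then, with $\Omega$ defined from the $N-1$ singular values of $\xi$,
\[
\int_E\Omega(\xi)\,d\xi\,d\eta\,dg\,dg'\lessapprox\eps^{N(N+1)}\delta^{N-1}.
\]
\end{lemma}

\begin{proof}
We may assume $\delta\le1$. The matrix $gg^T-g'g'^T$ is the symmetric product of $x=g+g'$ and $y=g-g'$, and its norm is comparable to $|x||y|$. The substitutions $(x,y)\mapsto(2^jx,2^{-j}y)$ preserve this matrix and the measure. At the cost of a logarithm we may therefore assume that $|g|,|g'|\lesssim\sqrt\delta$.

Fix $\xi$ and $g$, and let $g_N$ be the component of $g$ normal to the range of $\xi$. By Lemma \ref{l-gram}, the square matrices $[\eta,g']$ satisfying the first condition have measure
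\[
\lesssim\eps^{N(N+1)}\det(\eps^2+\xi\xi^T+gg^T)^{-1/2}
\le\eps^{N(N+1)}(\eps^2+g_N^2)^{-1/2}\prod_{i<N}s_i^{-1}.
\]
This set of matrices is invariant under right rotations. The first $N-1$ singular values of its elements are at least $s_i-O(\eps)$. So the proportion with last column $O(\sqrt\delta)$ is $\lesssim\prod_{i<N}\sqrt\delta/(s_i+\sqrt\delta)$. Integration over $|g|\lesssim\sqrt\delta$ leaves
\[
\lessapprox\eps^{N(N+1)}\delta^{N-1}\prod_{i<N}s_i^{-1}(s_i+\sqrt\delta)^{-1}.
\]
Now apply \eqref{svd} with $N-1$ columns.
\end{proof}

\subsection{Proof of Proposition \ref{p-rot}}

There is nothing to prove for $m\le1$. After an isometry on the left, we may assume that the rows of $\xi O$ and $\xi O'$ are $s_ie_i$ and $s_ie_i'$, $1\le i\le m$, where $(e_i)$ and $(e_i')$ are independent random orthonormal bases of $H$. The inequality is trivial if $s_1^3\le2\eps$. Apart from the logarithm, it is invariant under $(\xi,\eps)\mapsto(t\xi,t^3\eps)$. So we assume $s_1=1$.

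For $m=2$ we have $\sum_je_{1j}^3=6^{-1/2}\cos3\vartheta$ with $\vartheta$ uniform. The probability is therefore $\lessapprox\eps\le\eps^{2\nu_3}$.

Let $m\ge3$, and assume the proposition for $\ell-3$. Put $w=(e_1,e_1')\in W$ and $N=m-2$. Let $P(w)$ be the conditional probability, given $w$, of the event in \eqref{rot}. It vanishes unless $|M_3(w)|\le\eps$. Fix $w$ with $\tau=\tau(w)>0$. Let $B'\subset\R^N$ be a large fixed ball, and let $\mathcal S$ be the set of $h\in(B')^{2\ell}$ satisfying
\begin{equation}\label{six}
\begin{aligned}
&\Big|\sum\varsigma_jh_j\Big|,\quad\Big|\sum\varsigma_jw_jh_j\Big|,\quad\Big|\sum\varsigma_jh_j^{\otimes2}\Big|\ \le C\eps^2,\\
&\Big|\sum\varsigma_jw_j^2h_j\Big|,\quad\Big|\sum\varsigma_jw_jh_j^{\otimes2}\Big|,\quad\Big|\sum\varsigma_jh_j^{\otimes3}\Big|\ \le C\eps .
\end{aligned}
\end{equation}
We estimate $|\mathcal S|$ from both sides.

\medskip\noindent\emph{Lower bound.}
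Decompose the rows of the matrix $(h_1,\dots,h_\ell)$ along $\mathbf1=(1,\dots,1)$, along $e_1$, and along the orthogonal complement of these two vectors, which has dimension $N+1$:
\[
(h_1,\dots,h_\ell)=u\otimes\mathbf1+v\otimes e_1+\Gamma^{1/2}F .
\]
Here $u,v\in\R^N$, the matrix $\Gamma$ is positive definite, and $F$ has orthonormal rows. In these coordinates Lebesgue measure is $c\,du\,dv\,d\Gamma\,dF$, with $dF$ the invariant probability measure \cite[Theorem 2.1.14]{Mu}. Use coordinates $u',v',\Gamma',F'$ for the other $\ell$ points.

Let $|u|,|v|\le1$, and let the ordered eigenvalues of $\Gamma$ be at most $s_2^2,\dots,s_{m-1}^2$. The eigenvalues have density $c\prod_{i<j}|\gamma_i-\gamma_j|$. Taking $\gamma_i\in[4^{-i}s_{i+1}^2,2\cdot4^{-i}s_{i+1}^2]$, we see that these $\Gamma$ have measure
\[
\gtrsim\prod_{i=2}^{m-1}s_i^{2(m-i)}=\Omega(\xi)^{-1}.
\]
Write $\Gamma^{1/2}=G\operatorname{diag}(s_2,\dots,s_{m-1})U$, where $G$ is a contraction and $U$ is orthogonal. Given $w$, the matrices $UF$ and $UF'$ are distributed like those with rows $e_2,\dots,e_{m-1}$ and $e_2',\dots,e'_{m-1}$.

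Suppose first that $(u',v',\Gamma')=(u,v,\Gamma)$. Then the points $(w_j,h_j)$ are distributed like a bounded affine image of the columns of $\xi O$ and $\xi O'$. So they satisfy $M_1=M_2=0$, and $M_3=O(\eps)$ with probability at least $P(w)$. Now allow
\[
|u'-u|\le\eps^2,\qquad|v'-v|\le\eps^2,\qquad0\le\Gamma'-\Gamma\le\eps^2 .
\]
The first two moments change by $O(\eps^2)$. Since $\Gamma'^{1/2}-\Gamma^{1/2}=O(\eps)$, the points, and hence the third moments, change by $O(\eps)$. Thus \eqref{six} holds, and
\begin{equation}\label{lower}
|\mathcal S|\gtrsim\eps^{4N+N(N+1)}\,\Omega(\xi)^{-1}P(w).
\end{equation}

\medskip\noindent\emph{Upper bound.}
For linear, quadratic and cubic forms $L,Q,R$ on $\R^N$, put
\[
I(L,Q,R)=\int_{B'}e^{i(L+Q+R)(h)}\,dh,\qquad G_i(Q,R)=\int|I(L,Q,R)|^{2i}\,dL .
\]
Majorize each of the six conditions in \eqref{six} by a rescaled nonnegative bump function with nonnegative Fourier transform, and apply Fourier inversion. For the three conditions that are linear in $h$, bound the Fourier transform by its maximum. This gives
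\[
|\mathcal S|\lesssim\eps^{5N}\,\mathbb E\int\prod_j\big|I(L_0+w_jL_1+w_j^2L_2,\ Q_0+w_jQ_1,\ R)\big|\,dL_0\,dL_1\,dL_2 .
\]
Here $Q_0,Q_1,R$ are independent random forms. Their characteristic functions are supported in balls of radii $O(\eps^2)$, $O(\eps)$, $O(\eps)$.

Apply Lemma \ref{l-triple} to the integrand. For each triple $a,b,c$, take $L_0+w_jL_1+w_j^2L_2$, $j=a,b,c$, as new variables. The Jacobian is $V_{abc}^N\gtrsim\tau^N$, and $G_1$ is constant by Plancherel's theorem. Therefore
\begin{equation}\label{upper1}
|\mathcal S|\lesssim\eps^{5N}\tau^{-N}\max_{|w_a-w_b|\gtrsim\tau}\mathbb E\big[G_{\ell-3}(Q_0+w_aQ_1,R)\,G_2(Q_0+w_bQ_1,R)\big].
\end{equation}

Plancherel's theorem also shows that $G_i(Q,R)$ is a constant times the integral of $\exp(\sqrt{-1}\,(Q\cdot M_2+R\cdot M_3))$ over $(B')^{2i}\cap\{M_1=0\}$. So the expectation in \eqref{upper1} is at most a constant times the measure of the set of $z'\in(B')^{2\ell-6}$, $z''\in(B')^4$, within the subspace $M_1(z')=M_1(z'')=0$, for which
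\[
|M_2(z')+M_2(z'')|\lesssim\eps^2,\quad
|w_aM_2(z')+w_bM_2(z'')|\lesssim\eps,\quad
|M_3(z')+M_3(z'')|\lesssim\eps .
\]
The first two conditions give $|M_2(z'')|\lesssim\eps/\tau$.

The two halves of $z'$ have a common barycenter. They are described by two matrices $\xi',\eta'$ of size $N\times(N-1)$, since $\ell-4=N-1$. Likewise $z''$ is described by a barycenter and two vectors $g,g'$. We have
\[
M_2(z')=\xi'\xi'^T-\eta'\eta'^T,\qquad M_2(z'')=gg^T-g'g'^T .
\]
Rotate $\xi'$ and $\eta'$ at random, keeping everything else fixed. Only the cubic condition is affected. By the induction hypothesis in the form \eqref{rot2}, it holds with probability $\lessapprox\eps^{2\nu_{\ell-3}}(\Omega(\xi')+\Omega(\eta'))$. By symmetry and Lemma \ref{l-extra} with $\delta=\eps/\tau$,
\begin{equation}\label{upper2}
|\mathcal S|\lessapprox\eps^{4N+N(N+1)}\,\eps^{2\nu_{\ell-3}}\,(\eps/\tau)^{2N-1}.
\end{equation}

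\medskip\noindent\emph{Conclusion.}
Since $2N-1=2m-5$, the bounds \eqref{lower} and \eqref{upper2} give
\[
\Omega(\xi)^{-1}P(w)\lessapprox\eps^{2\nu_{\ell-3}}\big(\eps/\tau(w)\big)^{2m-5}.
\]
The left side is also at most $1$. We integrate over $\{|M_3(w)|\le\eps\}$ using Lemma \ref{l-tau}. The set $\tau\le\eps^{m^2}$ contributes $O(\eps^{m^2})$. Each of the $O(|\log\eps|)$ remaining dyadic ranges of $\tau$ contributes $\lessapprox\eps^{2\nu_{\ell-3}+2m-4}$, which equals $\eps^{2\nu_\ell}$ by \eqref{recursion}. This proves Proposition \ref{p-rot}, and with it \eqref{mean}. \qed

\section{Microlocal techniques: from averages to individual caustics}\label{s-micro}

\subsection{Proof of \eqref{main2}}

By H\"older's inequality it suffices to take $q=2\ell$ with $\ell\le d+2$. Fix a small $\eta>0$ and an integer $D\ge\max(D_0,1/\eta)$. Split $a$ smoothly into $O(\lambda^{d\eta})$ pieces, supported in balls of radius $\lambda^{-\eta}$ with centers in $\operatorname{supp}a$.

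Let $a'$ be a piece with center $\alpha^0$, and let $P$ be the Taylor polynomial of $S$ of degree $D$ at $\alpha^0$. After rescaling, the functions $a'e^{-i\lambda(S-P)}$ are bounded in $C_0^\infty$. They are thus uniformly bounded Fourier multipliers on $L^q$. For large $\lambda$ it therefore suffices to treat the phase $P$ with an amplitude $\chi$ that equals $1$ near $\alpha^0$ and has small support independent of $\lambda$.

Let $g$ range over the real span of the monomials of degrees $2$ and $3$, and let $d_1$ be its dimension. Let $\varphi(g)\ge0$ be a bump function with small support and $\varphi(0)=1$. Let $\psi(x)\ge0$ be a bump function equal to $1$ on a large ball. The $x$ outside this ball contribute negligibly, by integration by parts. So we must bound $U(0)$, where
\[
U(g)=\varphi(g)\int\psi(x)\Big|\lambda^{d/2}\int e^{i\lambda(x\cdot\alpha-(P+g)(\alpha))}\chi(\alpha)\,d\alpha\Big|^{2\ell}dx .
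\]
By \eqref{mean}, $\|\widehat U\|_{L^\infty}\le\|U\|_{L^1}\lesssim\lambda^{\nu_\ell+\eta}$.

On the other hand, $\lambda^{-\ell d}\widehat U(\zeta)$ is an oscillatory integral in $(g,x,z)$ with a fixed amplitude and the polynomial phase $\lambda\Phi-\zeta\cdot g$, where
\[
\Phi=\sum_j\varsigma_j\big(x\cdot z_j-(P+g)(z_j)\big).
\]
We have $\partial_x\Phi=M_1(z)$, $\partial_{z_j}\Phi=\varsigma_j(x-\nabla(P+g)(z_j))$, and $|\partial_g\Phi|\lesssim|M_2(z)|+|M_3(z)|$. By Lemma \ref{l-generic}(i), weak stability gives
\[
|\partial_g\Phi|\lesssim|\partial_{(x,z)}\Phi|
\]
on a fixed \emph{complex} neighborhood of the support of the amplitude. Hence $|\nabla(\lambda\Phi-\zeta\cdot g)|\gtrsim|\zeta|$ on that neighborhood. A finite partition of unity and Lemma \ref{l-ns} give
\[
|\widehat U(\zeta)|\le C_M\lambda^{\ell d}(1+|\zeta|)^{-M}\qquad\text{for every }M.
\]
Use the first bound on $\widehat U$ for $|\zeta|\le\lambda^\eta$ and the second elsewhere. Fourier inversion gives $U(0)\lesssim\lambda^{\nu_\ell+(d_1+1)\eta}$. Summing over the pieces and taking $\eta$ small proves \eqref{main2}. The uniformity follows from Lemma \ref{l-generic}(iii).

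\subsection{Lower bounds}

\begin{lemma}\label{l-lower}
Let $S$ be any smooth real function, let $2\le q<\infty$, and put $\sigma=\lambda^{-1/3}$. Let $K'$ be a compact subset of $\{a\ne0\}$. Then
\[
\|u_\lambda\|_{L^q}^q\gtrsim\int_{K'}\det\big(\sigma+|S''(\alpha)|\big)^{1-q/2}\,d\alpha,
\]
where $|S''|$ is the absolute value of the symmetric matrix $S''$.
\end{lemma}

\begin{proof}
Take a maximal $\sigma$-separated set $\{\alpha^j\}$ in $K'$. Let $u^j$ be obtained from $u_\lambda$ by multiplying the amplitude by a bump function adapted to the ball of radius $\sigma/2$ about $\alpha^j$. Interpolation between $L^2$ and $L^\infty$ gives $\sum\|u^j\|_{L^q}^q\lesssim\|u_\lambda\|_{L^q}^q$. Also $\|u^j\|^2_{L^2}\approx\sigma^d$.

Let $t_i$ be the eigenvalues of $|S''(\alpha^j)|$, and put $\Delta_j=\prod(\sigma+t_i)$. Cut the ball smoothly into boxes with sides $(\lambda(\sigma+t_i))^{-1/2}$ along the eigenvectors. On each box, $\lambda S$ is affine up to a term that can be absorbed in the amplitude. Each box thus contributes $O(\lambda^{-d/2})$ to $\|u^j\|_{L^1}$, and $\|u^j\|_{L^1}\lesssim\sigma^d\Delta_j^{1/2}$. H\"older's inequality,
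\begin{equation}\label{holder}
\|f\|_{L^2}^{2q-2}\le\|f\|_{L^1}^{q-2}\|f\|^q_{L^q},
\end{equation}
gives $\|u^j\|_{L^q}^q\gtrsim\sigma^d\Delta_j^{1-q/2}$. Finally, $\det(\sigma+|S''|)\approx\Delta_j$ within distance $\sigma$ of $\alpha^j$.
\end{proof}

If $S''(\alpha)$ is within $O(\sigma)$ of a matrix of corank $k$, the integrand is $\gtrsim\sigma^{k(1-q/2)}$. When this happens on a set of measure $\gtrsim\sigma^{k(k+1)/2}$, the integral is $\gtrsim\lambda^{k(q-k-3)/6}$. This proves \eqref{main3}.

For the lower bound in Theorem \ref{t-mean}, write $g=x\cdot\alpha+g'$, where $g'$ has no linear part. Apply the lemma to $S-g'$, with $g'$ in a large fixed ball. The $x$ outside a fixed ball are negligible. For each $\alpha$ and each $k\le d$, the matrix $(S-g')''(\alpha)$ is within $\sigma$ of corank $k$ for a set of $g'$ of measure $\gtrsim\sigma^{k(k+1)/2}$. This finishes the proof of Theorem \ref{t-mean}.

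\subsection{Proof of \eqref{main1}}

Apply \eqref{main2} and Lemma \ref{l-lower} with $q=4$ and an amplitude equal to $1$ on $K\supset\operatorname{supp}a$. This is possible because weak stability is an open condition. Since $\det(\sigma+|S''|)\lesssim\sigma$ where $|\D|\le\sigma$, we obtain
\begin{equation}\label{sublevel}
|\{\alpha\in K:\ |\D(\alpha)|\le\sigma\}|\le C_\eps\sigma^{1-\eps},\qquad0<\sigma\le1 .
\end{equation}

We now use the dyadic decomposition of \cite{Co}. Write $u_\lambda=\sum_\sigma u_{\lambda,\sigma}+\tilde u_\lambda$, where $\lambda^{-\gamma}\le\sigma\lesssim1$ is dyadic. The amplitude of $u_{\lambda,\sigma}$ is smoothly localized to $\sigma/2\le|\D|\le2\sigma$, and that of $\tilde u_\lambda$ to $|\D|\lesssim\lambda^{-\gamma}$. By \eqref{sublevel},
\[
\|u_{\lambda,\sigma}\|_{L^2}\lesssim\sigma^{1/2-\eps},\qquad\|\tilde u_\lambda\|_{L^2}\lesssim\lambda^{-\gamma/3}.
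\]

Let $Z$ be the set of solutions of $\nabla S=x$ near $K$ with $|\D|\ge\sigma/4$. At these points $(S'')^{-1}=O(1/\sigma)$. By the inverse function theorem, $Z$ is $c\sigma$-separated. For the same reason, $|x-\nabla S|\gtrsim\sigma\min(\sigma,\operatorname{dist}(\cdot,Z))$ on the support of the amplitude. The constants in the methods of stationary and non-stationary phase \cite[\S7.7]{Ho} therefore grow at most polynomially in $1/\sigma$, and
\[
|u_{\lambda,\sigma}(x)|\lesssim\sigma^{-1/2}\,\#Z+\sigma^{-C_0}\lambda^{-1},\qquad C_0=C_0(d).
\]
We take $\gamma=1/C_0$.

To count $Z$, cover it by $O(\sigma^{-\eps})$ balls of radius $\sigma^{\eps/d}$. On each doubled ball, approximate $S$ within $O(\sigma^4)$ in $C^2$ by a Taylor polynomial whose degree depends only on $\eps$ and $d$. For small $\sigma$, each point of $Z$ moves by $O(\sigma^3)$ to a nondegenerate solution of the polynomial system. B\'ezout's theorem gives $\#Z\lesssim\sigma^{-\eps}$.

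Interpolation now yields $\|u_{\lambda,\sigma}\|_{L^q}\lesssim\sigma^{2/q-1/2-\eps}$. This is summable for $q<4$ and small $\eps$. For $q=4$, together with \eqref{main2}, it gives $\|\tilde u_\lambda\|_{L^4}\lesssim\lambda^\eps$ for every $\eps>0$. Interpolating with the $L^2$ bound, we see that $\tilde u_\lambda$ is bounded in $L^q$ for $q<4$. This finishes the proof of Theorem \ref{t-main}.

\subsection{Proof of Theorem \ref{t-fio}}

After a finite partition of unity, and modulo a smoothing operator and a cutoff in $x$, the kernel of $\F$ is
\[
\int e^{i(x\cdot\theta-S(y,\theta))}a(y,\theta)\,d\theta,\qquad a\in S^\mu_{1,0}.
\]
Let $\F_\lambda$, with kernel $K_\lambda$, be the part where $\theta_n\approx\lambda$. Substituting $\theta=\tau(\alpha,1)$ and $x=(x',x_n)$ gives
\[
K_\lambda(x,y)=\int_{\tau\approx\lambda}e^{i\tau x_n}\,\tau^{\mu+d/2}\,u_{\tau,y}(x')\,d\tau .
\]
Here $u_{\tau,y}$ has the form \eqref{u} with phase $S(y,\alpha,1)$, and Theorem \ref{t-main} applies to it uniformly. The Hausdorff--Young inequality in $x_n$ and Minkowski's inequality give
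\[
\|\F_\lambda\|_{L^1\to L^r}\le\sup_y\|K_\lambda(\cdot,y)\|_{L^r}
\lesssim\lambda^{\mu+\frac{n+1}2-\frac1r+\frac{\nu(r)}r+\eps},\qquad2\le r\le2n+2,
\]
with $\eps=0$ if $r<4$.

Interpolate this with $\|\F_\lambda\|_{L^2\to L^2}\lesssim\lambda^\mu$, choosing $r$ so that $\delta_q=(1-2/r)\delta_p$. The condition $r\le2n+2$ becomes $\delta_q\le\frac n{n+1}\delta_p$, and $2\delta_p\,\nu(r)/r=\kappa(p,q)$. Thus
\[
\|\F_\lambda\|_{L^p\to L^q}\lesssim\lambda^{\mu+n\delta_p+\delta_q+\kappa(p,q)+\eps},
\]
with $\eps=0$ if $\delta_q<\delta_p/2$. Up to rapidly decreasing errors, $\F_\lambda$ acts on and produces frequencies comparable to $\lambda$. The embeddings $L^p\subset B^0_{p,2}$ and $B^0_{q,2}\subset L^q$ therefore let us sum without loss. \qed

\section{Estimates for half-wave operators}\label{s-wave}

Let $n\ge2$. Extend a real function $S\in C^\infty(\mathbb S^{n-1})$ to $\R^n$ by homogeneity of degree one. The Fourier multiplier $e^{-iS(D)}$ is the propagator, at time one, of the equation $i\partial_tv=S(D)v$.

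\begin{theorem}
For $S$ in an open dense subset of $C^\infty(\mathbb S^{n-1},\R)$, and for $p,q,\eps$ as in Theorem \ref{t-fio},
\[
e^{-iS(D)}:\ L^p_{n\delta_p+\delta_q+\kappa(p,q)+\eps}(\R^n)\to L^q(\R^n).
\]
If $n-1=k(k+1)/2$ and $S''$ has rank $n-1-k$ at some point, then in the sector \eqref{sector} the estimate fails for every $\eps<0$.
\end{theorem}

\begin{proof}
Cover the sphere by finitely many compact pieces of projective charts, and apply Lemma \ref{l-generic}(iii) in each. The kernel estimates in the proof of Theorem \ref{t-fio} are global in $x$, and the low frequency part of the kernel belongs to $L^1\cap L^\infty$. This proves the first assertion.

For the second, let $d=n-1$ and $\sigma=\lambda^{-1/3}$. Let $\hat f$ be a bump function adapted to the set of $\theta$ with $|\theta|\approx\lambda$ that lie within angle $\sigma$ of the given point. This set has volume $V\approx\lambda^n\sigma^d$, and $\|f\|_{L^p}\lesssim V^{1-1/p}$. Put $v=e^{-iS(D)}f$. Then $\|v\|_{L^2}^2\approx V$. Cutting the angular variables into boxes as in Lemma \ref{l-lower} gives $\|v\|_{L^1}\lesssim\sigma^{-(d-k)/2}$. By \eqref{holder},
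\[
\frac{\|v\|_{L^q}}{\|f\|_{L^p}}\gtrsim V^{\delta_p+\delta_q}\sigma^{(d-k)\delta_q}
\approx\lambda^{n\delta_p+\delta_q+((d+k)\delta_q-d\delta_p)/3}.
\]
For $d=k(k+1)/2$, the last term in the exponent is the $k$-th term of \eqref{kappa}.
\end{proof}

By Example \ref{ex}, each sector is thus sharp, up to the $\eps$, for a nonempty open set of symbols in a suitable dimension.

\appendix

\section{Genericity of weak stability}\label{a-generic}

We prove Lemma \ref{l-generic}. Here $\ell=d+2$, so that $D_0=4\ell-1$.

\medskip

(i) We use Kergin interpolation \cite{Ke,Mi} at the nodes $x_0,\dots,x_{D_0}$ obtained by listing each $z_j$ twice. It assigns to a polynomial $F$ the polynomial
\[
\mathcal K_zF(x)=\sum_{i=0}^{D_0}\int_{\Sigma_i}F^{(i)}(t_0x_0+\dots+t_ix_i)(x-x_0,\dots,x-x_{i-1})\,dt
\]
in $\mathcal P_{D_0}$, where $\Sigma_i$ is the standard simplex. At each $z_j$, the gradients of $\mathcal K_zF$ and $F$ agree. This is a polynomial identity in the nodes, so it holds for complex nodes as well.

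Let $P_0$ and $P_1$ be the Taylor polynomials of $S$ at $\alpha^0$ of degrees $D_0$ and $D$. Suppose that $P\in\mathcal P_D$ is close to $P_1$ and that the $z_j$ are close to $\alpha^0$. The formula shows that $\mathcal K_z(P-P_0)$ is small. So in \eqref{ws} we may replace $P$ by $P_0+\mathcal K_z(P-P_0)$, which lies in $\mathcal P_{D_0}$ and is close to $P_0$. Conversely, if $P\in\mathcal P_{D_0}$ is close to $P_0$, replace it by $P_1+\mathcal K_z(P-P_1)$.

\medskip

(ii) The local algebra of a stable germ has dimension at most $d+1$. By Nakayama's lemma, it does not change when $S$ is replaced by $P_0$. Apply the Weierstrass preparation theorem to the finite holomorphic map germ $(P,z)\mapsto(P,\nabla P(z))$ at $(P_0,\alpha^0)$. Each monomial of degree $2$ or $3$ can then be written as
\[
z^\beta=v_0(P,\nabla P(z))+v(P,\nabla P(z))\cdot z
\]
with $v_0,v$ holomorphic. Substitute $z=z_j$, replace $\nabla P(z_j)$ by $\nabla P(z_1)$ with an error $O(|\nabla P(z_j)-\nabla P(z_1)|)$, and sum with the signs $\varsigma_j$. Since $\sum\varsigma_j=0$, this gives \eqref{ws}.

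\medskip

(iii) The Taylor polynomials depend continuously on $(S,\alpha^0)$. This gives openness and local uniformity.

Density is a form of Teissier's idealistic Bertini theorem \cite{Te}. Fix $D\ge D_0$, and consider the polynomial
\[
\Phi(P,x,z)=\sum_j\varsigma_j\big(x\cdot z_j-P(z_j)\big)\qquad\text{on }\mathcal P_D\times\C^d\times(\C^d)^{2\ell}.
\]
By Hironaka's theorem \cite{Hi}, the set $\Phi^{-1}(0)$ has a finite algebraic stratification satisfying Thom's condition. This means that any limit of the covectors $d\Phi/|d\Phi|$, along a sequence in $\{\Phi\ne0\}$ converging to a point of a stratum, annihilates the tangent space of that stratum.

By the algebraic Sard theorem, every $P$ outside a proper algebraic subset of $\mathcal P_D$ is a regular value of the projections of all strata to $\mathcal P_D$. Over such a $P$, no limit covector has vanishing $(x,z)$-part. Therefore $|\partial_P\Phi|\le C|\partial_{(x,z)}\Phi|$ near every point of $\Phi^{-1}(0)$ lying over $P$.

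Apply this near the point $x=\nabla P(\alpha^0)$, $z_1=\dots=z_{2\ell}=\alpha^0$. For nearby $P'$ and $z$, choose $x=\nabla P'(z_1)$. This gives \eqref{ws} in degree $D$. By (i), all real polynomials of degree at most $D$ outside a proper algebraic set are weakly stable everywhere. Since polynomials are dense in $C^\infty(U,\R)$, the proof is complete. \qed

\section{Non-stationary phase in the complex domain}\label{a-ns}

The constant in the next lemma does not depend on the size of the coefficients of the phase. The proof combines the classical deformation of contours along a gradient flow with uniform bounds from semialgebraic geometry. For a different use of such bounds in oscillatory integrals, see \cite{BGZZ}.

\begin{lemma}\label{l-ns}
Let $P$ be a real polynomial of degree at most $D$ in $N$ variables. Assume that $|\nabla P(z)|\ge A\ge1$ for all $z\in\C^N$ with $|z|\le3$. Then, for smooth $a$ compactly supported in the open unit ball of $\R^N$,
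\[
\Big|\int e^{iP}a\,dx\Big|\le C_{N,D,M}\,A^{-M}\|a\|_{C^{2M+1}},\qquad M=1,2,\dots
\]
\end{lemma}

\begin{proof}
Let $Y$ be the closed real ball of radius $2$, and put
\begin{align*}
Z&=\{z\in\C^N:\ |z|\le3,\ |\operatorname{Im}z|\le A^{-1/2},\ \operatorname{Im}P(z)\ge0\},\\
Z_0&=\{z\in Z:\ \operatorname{Im}P(z)\ge A^{1/2}\ \text{ or }\ |\operatorname{Re}z|\ge1\}.
\end{align*}
Move $Y$ for time $A^{-1/2}$ along the unit vector field $i\,\overline{\nabla P}/|\nabla P|$. The function $\operatorname{Im}P$ increases at rate at least $A$. So $Y$ stays in $Z$, its boundary stays in $Z_0$, and at the end all of it lies in $Z_0$. Thus the class of $Y$ in $H_N(Z,Z_0)$ is zero.

The sets $(Z,Z_0,Y)$ form a semialgebraic family with parameters $(P,A)$. By Hardt's triviality theorem and the triangulation theorem \cite[Theorems 9.3.2 and 9.2.1]{BCR}, they admit compatible triangulations by finitely many simplicial complexes, through semialgebraic homeomorphisms of bounded complexity. Consequently $Y=\partial Y_1+Y_0$, where $Y_1$ is an $(N+1)$-chain in $Z$ and $Y_0$ is an $N$-chain in $Z_0$. Both consist of boundedly many semialgebraic simplices of bounded complexity, with bounded coefficients. By the Cauchy--Crofton formula, their volumes are bounded in terms of $N$ and $D$.

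Normalize $\|a\|_{C^{2M+1}}=1$, and set
\[
\tilde a(x+iy)=\sum_{|\beta|\le2M}\frac{\partial^\beta a(x)\,(iy)^\beta}{\beta!},\qquad
\omega=e^{iP}\tilde a\,dz_1\wedge\dots\wedge dz_N .
\]
Then $|\bar\partial\tilde a|\lesssim|y|^{2M}$, and $\tilde a=0$ for $|x|\ge1$. Hence $|d\omega|\lesssim A^{-M}$ on $Z$, and $|\omega|\lesssim e^{-\sqrt A}$ on $Z_0$. Stokes' formula holds for semialgebraic chains \cite{HLTV}, so
\[
\int_Y\omega=\int_{Y_1}d\omega+\int_{Y_0}\omega=O(A^{-M}).\qedhere
\]
\end{proof}

\end{document}
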